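\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\sD}{\mathsf D}

\begin{document}
\title[Non-relativistic limit for Maxwell--Klein--Gordon]{Uniform-in-time non-relativistic limit for the Maxwell--Klein--Gordon equations}
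\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the non-relativistic limit of the massive Maxwell--Klein--Gordon equations in three space dimensions, for smooth compactly supported data of arbitrary size and without symmetry. Convergence to the Schr\"odinger--Poisson system was known on bounded time intervals. We prove that (1) the convergence holds in $L^2$ uniformly for all time, once the rest-energy phase is measured in proper time and the solutions are put in the radial gauge; in particular, the charge densities converge in $L^\infty(\R;L^1(\R^3))$; (2) for every sufficiently large light speed the solution decays and exhibits modified scattering, and its scattering states converge to those of the limit system. The main tool is a \emph{relativistic pseudo-conformal law} at the regularity of the energy. It comes from an \emph{almost conservation of the total number of particles and antiparticles} on hyperboloids.
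\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the Maxwell--Klein--Gordon equations on $\R\times\R^3$:
\begin{equation}\label{MKG}
\left\{\begin{aligned}
&\eps^2D_t^2\phi-D\cdot D\phi+\eps^{-2}\phi=0,\\
&\dv E=\eps^2\im(\bar\phi D_t\phi),\qquad \curl B-\eps\partial_tE=\eps\im(\phi\overline{D\phi}),
\end{aligned}\right.
\end{equation}
where $\phi$ is complex-valued, $(A_0,A)$ is a real potential, and
\[
D_t=\partial_t+iA_0,\quad D=\nabla+i\eps A,\quad E=\nabla A_0-\eps\partial_tA,\quad B=\curl A .
\]
The speed of light is $c=\eps^{-1}$. The Planck constant, the mass and the charge are set to one. A complex Klein--Gordon field describes charged spinless particles, and \eqref{MKG} couples these particles to the electromagnetic field which they generate.

As $c\to\infty$, one expects to recover Schr\"odinger waves which interact through the Coulomb force. The basic question is for how long this description is valid. Every solution eventually feels the relativistic dispersion relation, the Coulomb force has long range, and particles may annihilate with antiparticles into radiation. We show that, after two explicit phase corrections, the description is nevertheless valid for all time and for data of any size.

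\subsection{Set-up and a formal WKB expansion}

We impose the Coulomb gauge $\dv A=0$ and the initial data
\begin{equation}\label{data}
\phi(0)=\varphi_0,\quad D_t\phi(0)=\eps^{-2}\varphi_1,\quad A(0)=\mathbf a_0,\quad \partial_tA(0)=\eps^{-1}\mathbf a_1 .
\end{equation}
Throughout the paper, $\varphi_0,\varphi_1,\mathbf a_0,\mathbf a_1$ are smooth, independent of $\eps$ and supported in a ball $\{|x|\le r_0\}$, and $\dv\mathbf a_0=\dv\mathbf a_1=0$. We denote the global solution by $(\phi^\eps,A_0^\eps,A^\eps)$, and we split $\phi^\eps$ into its particle and antiparticle parts
\[
\phi^\eps_\pm=\tfrac12\big(\phi^\eps\mp i\eps^2D_t\phi^\eps\big).
\]
The charge density is $\dv E=|\phi_+^\eps|^2-|\phi^\eps_-|^2$. The WKB ansatz $\phi^\eps_\pm\approx e^{\pm it/\eps^2}v_\pm$, $A_0^\eps\approx V$ leads to the Schr\"odinger--Poisson system
\begin{equation}\label{SP}
\pm2i(\partial_t+iV)v_\pm-\Delta v_\pm=0,\quad \Delta V=|v_+|^2-|v_-|^2,\quad v_\pm(0)=\tfrac12(\varphi_0\mp i\varphi_1).
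\end{equation}

For large times we modify the ansatz in two ways. First, we introduce the velocity, the proper time and the Lorentz factor of the rays from the point $(t,x)=(-1,0)$:
\[
y=\frac{x}{1+t},\qquad s=\big((1+t)^2-\eps^2|x|^2\big)_+^{1/2},\qquad \gamma=(1-\eps^2|y|^2)^{-1/2},
\]
the last one for $|y|<\eps^{-1}$. We replace the phase $t/\eps^2$ by
\[
\Psi^\eps(t,x)=\frac{s-1}{\eps^2}+\frac{|x|^2}{2(1+t)} .
\]
Note that $\Psi^\eps=t/\eps^2+O(\eps^2)$ on bounded sets. Second, we integrate the potentials along the rays:
\[
\Theta^\eps(t,x)=\int_0^t(A_0^\eps+\eps y\cdot A^\eps)\big(t',(1+t')y\big)\,dt',\qquad
\Theta(t,x)=\int_0^tV\big(t',(1+t')y\big)\,dt'.
\]
Multiplication by $e^{i\Theta^\eps}$ is the passage to the radial (Cronstr\"om) gauge, and $e^{i\Theta}$ plays the same role for \eqref{SP}. These factors absorb the long-range Coulomb phases. The corresponding profiles are
\begin{equation}\label{profiles}
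\begin{aligned}
z^\eps_\pm(t,y)&=(1+t)^{3/2}e^{\mp i(s-1)/\eps^2}e^{i\Theta^\eps}\phi^\eps_\pm(t,x),\\
z_\pm(t,y)&=(1+t)^{3/2}e^{\pm i|x|^2/(2(1+t))}e^{i\Theta}v_\pm(t,x).
\end{aligned}
\end{equation}

\subsection{Main results}

For Klein--Gordon equations with a power nonlinearity, the non-relativistic limit on bounded time intervals was established in the energy space by Machihara, Nakanishi and Ozawa \cite{MNO} and by Masmoudi and Nakanishi \cite{MN1}. Nakanishi \cite{Nak} proved the convergence of scattering operators. For the cubic equation in two dimensions, Lei and Wu \cite{LW} obtained the error bound $O(\eps^2)$ uniformly in time, using a Schr\"odinger-wave profile. They also showed that the error made with a Schr\"odinger profile grows in time. Their paper is the starting point of this one. Recently, Lu and Zheng \cite{LZ} proved uniform-in-time estimates for the Klein--Gordon--Schr\"odinger system in dimensions $d\ge4$. In these global results the interaction has short range.

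For \eqref{MKG}, convergence to \eqref{SP} was proved independently by Bechouche, Mauser and Selberg \cite{BMS} and by Masmoudi and Nakanishi \cite{MN2}, on bounded time intervals. We are not aware of an earlier result which is uniform in time. Our first theorem provides one.

\begin{thm}\label{thm:limit}
For all data \eqref{data},
\begin{equation}\label{main}
\lim_{\eps\to0}\ \sup_{t\ge0}\ \big\|e^{i\Theta^\eps}\phi^\eps_\pm(t)-e^{\pm i\Psi^\eps}e^{i\Theta}v_\pm(t)\big\|_{L^2(\R^3)}=0 .
\end{equation}
In particular, the densities of the two species, and hence the charge density, converge uniformly in time:
\begin{equation}\label{densities}
\lim_{\eps\to0}\ \sup_{t\in\R}\ \big\||\phi^\eps_\pm(t)|^2-|v_\pm(t)|^2\big\|_{L^1(\R^3)}=0 .
\end{equation}
\end{thm}

The norms $\|v_\pm(t)\|_{L^2}$ are conserved, so these statements do not follow from decay of the two solutions.

Theorem \ref{thm:limit} requires an understanding of \eqref{MKG} as $t\to\infty$. Global existence is due to Eardley and Moncrief \cite{EM} and to Klainerman and Machedon \cite{KM}. In the massless case, Yang and Yu \cite{YY} described the behavior of large solutions. In the massive case, decay was proved for small data by Psarelli \cite{Psa} and by Klainerman, Wang and Yang \cite{KWY}, and for a small scalar field in a large Maxwell field by Fang, Wang and Yang \cite{FWY}. Chen \cite{Chen} obtained the asymptotics of small solutions. These results do not reach our regime. In units with $c=1$ our scalar datum is $\eps^2\varphi_0(\eps\,\cdot)$, and
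\[
\int|X|^{p}\,|\eps^2\varphi_0(\eps X)|^2\,dX=C\eps^{1-p},
\]
whereas \cite{FWY}, for instance, requires this integral to be small for some $p>1$. This reflects the fact that the limit dynamics is a large solution of \eqref{SP}.

Our second theorem describes the long-time behavior in this regime. Let $\Sigma_s$ be the hyperboloid of proper time $s$, with the metric induced by $-\eps^{-2}dt^2+|dx|^2$. Let $D_\Sigma$ be the covariant gradient along $\Sigma_s$, and let $E_\Sigma,B_\Sigma$ be the fields in the rest frame of its normal. We show in Lemma \ref{lem:SP} that the limits $z_{\pm,\infty}=\lim_{t\to\infty}z_\pm(t)$ exist in $L^2(\R^3)$.

\begin{thm}\label{thm:scatter}
There exist $\eps_0>0$ and $C$, depending only on $r_0$ and on $\|(\varphi_0,\varphi_1)\|_{H^1\cap L^\infty}+\|\mathbf a_0\|_{H^1}+\|\mathbf a_1\|_{L^2}$, such that the following hold for $0<\eps\le\eps_0$.
\begin{enumerate}
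\item For all $s\ge1$,
\[
\int_{\Sigma_s}\big(|D_\Sigma\phi^\eps|^2+|E_\Sigma|^2+|B_\Sigma|^2\big)\le Cs^{-1}.
\]
\item There exist $z^\eps_{\pm,\infty}\in L^2(\R^3)$, vanishing for $|y|\ge\eps^{-1}$, such that
\[
\lim_{s\to\infty}\Big\|e^{i\Theta^\eps}\phi^\eps-s^{-3/2}\gamma^{-2}\sum_\pm e^{\pm i(s-1)/\eps^2}z^\eps_{\pm,\infty}(y)\Big\|_{L^2(\Sigma_s)}=0 .
\]
\item As $\eps\to0$, we have $z^\eps_{\pm,\infty}\to z_{\pm,\infty}$ in $L^2(\R^3)$.
\end{enumerate}
\end{thm}

Thus the limits $t\to\infty$ and $c\to\infty$ commute.

\begin{remark}
The phase $\Psi^\eps$ in \eqref{main} cannot be replaced by $t/\eps^2$ unless $v_\pm=0$. Indeed, $\Psi^\eps-t/\eps^2$ is $(1+t)$ times a function of $y$ whose gradient is non-zero almost everywhere. By Lemma \ref{lem:SP} and the Riemann--Lebesgue lemma, for each fixed $\eps$,
\[
\lim_{t\to\infty}\big\|(e^{\pm i\Psi^\eps}-e^{\pm it/\eps^2})v_\pm(t)\big\|_{L^2}^2=2\|v_\pm(0)\|_{L^2}^2 .
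\]
\end{remark}

\begin{remark}
We do not obtain a rate in \eqref{main}, since Lemma \ref{lem:SP} is proved by compactness. Also, $\eps_0$ depends on the data, so Theorem \ref{thm:scatter} does not cover arbitrary data at a fixed light speed.
\end{remark}

\subsection{Key ingredients of the proofs}\

\medskip
$\bullet$ \emph{A relativistic pseudo-conformal law.}
Large solutions of \eqref{SP} decay because of the pseudo-conformal law; see \cite{HO} and \eqref{pc} below. We look for its analogue on the hyperboloids, which have been the natural slices for Klein--Gordon equations since the work of Klainerman \cite{Kla}. In the radial gauge, which was also used in \cite{Psa}, and in the time variable $\tau=\log(s/\eps^2)$, the system \eqref{MKG} becomes the following system on the hyperbolic space $\Hy$:
\begin{equation}\label{H}
\ddot w+\Omega^2w=0,\qquad \dot E=\curl B-\im(w\overline{Dw}),\qquad \dv E=\im(\bar w\dot w).
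\end{equation}
Here $A(\tau)$ is a real one-form on $\Hy$, $D=d+iA$, $E=-\dot A$, $B=\curl A$, and
\[
\Omega=(\Lambda^2+m^2)^{1/2},\qquad \Lambda^2=D^*D-1\ge0,\qquad m=e^\tau .
\]
We call a smooth solution \emph{regular} if $w$ has compact support on compact time intervals and $F=(E,B)$ is continuous in time with values in $L^2\cap L^\infty$. We define the positive and negative waves $w_\pm=2^{-1/2}(w\mp i\Omega^{-1}\dot w)$, and
\begin{equation}\label{NG}
\begin{aligned}
\cE&=\sum_\pm\|\Omega w_\pm\|_2^2+\|F\|_2^2,& N&=\sum_\pm\la\Omega w_\pm,w_\pm\ra,\\
G&=\cE-mN,& K&=m\sum_\pm\la(\Omega-m)w_\pm,w_\pm\ra .
\end{aligned}
\end{equation}
Thus $N$ is the number of particles \emph{plus} the number of antiparticles, and $G$ is the energy with the rest energy removed. Since $\frac12\Lambda^2\le\Omega(\Omega-m)\le\Lambda^2$,
\begin{equation}\label{coercive}
G\sim\sum_\pm\|\Lambda w_\pm\|_2^2+\|F\|_2^2 .
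\end{equation}

\begin{prop}\label{prop:key}
There are absolute constants $\delta_0,R_0>0$ with the following property. Let $(w,A)$ be a regular solution of \eqref{H} on $[\tau_0,\infty)$ with $e^{\tau_0}\ge R_0$ and $G(\tau_0)+N(\tau_0)\le\delta\le\delta_0$. Then
\[
\sup_{\tau\ge\tau_0}\big(G(\tau)+N(\tau)\big)+\int_{\tau_0}^\infty K(\tau)\,d\tau\lesssim\delta .
\]
\end{prop}

The data \eqref{data}, whatever their size, satisfy these hypotheses with $\delta=O(\eps)$.

\medskip
$\bullet$ \emph{Almost conservation of the particle number.}
Unlike the charge, $N$ is not conserved. In a slowly expanding universe it is an adiabatic invariant of the free field \cite{Par}, but here it also changes by a cubic term. Since $N$ is multiplied by $e^\tau$ in the definition of $G$, a direct estimate of this term fails by a factor $e^{\tau/2}$. However, a pair cannot annihilate into a single photon. The cubic term is therefore non-resonant, and we remove it by a normal form in the spirit of Shatah \cite{Sha}. The resonance function degenerates for fast collinear particles, and the null structure of \cite{KM} compensates for this. The remaining quartic term is essentially bounded by $\delta K$, and it is absorbed by the dissipation $K$. To use Fourier analysis, we compare $\Omega$ with the flat operator on balls of an intermediate size, in local Coulomb gauges.

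\medskip
$\bullet$ \emph{From weak to strong convergence.}
Proposition \ref{prop:key} gives far less than the linear decay rate, and we make no attempt to estimate the difference of two solutions. It does show that the profiles $z^\eps_\pm(t)$ hardly move in the weak topology at large times, uniformly in $\eps$. As the limit profiles converge strongly and the energy bounds the mass from above, this is enough for Theorem \ref{thm:limit}.

\subsection{Organization of the paper}
Section \ref{sec:pre} contains notation, three general lemmas and the known results that we use. Proposition \ref{prop:key} is proved in Section \ref{sec:key}. In Section \ref{sec:scatter} we prove parts (1) and (2) of Theorem \ref{thm:scatter}. Part (3) and Theorem \ref{thm:limit} are proved in Section \ref{sec:limit}.

\section{Preliminary}\label{sec:pre}

\subsection{Notations}
We write $f\lesssim g$ or $f=O(g)$ for $|f|\le Cg$, and $\la\xi\ra=(1+|\xi|^2)^{1/2}$. The $L^p$ norm is $\|\cdot\|_p$. The $L^2$ inner product $\la\cdot,\cdot\ra$ is linear in its first argument, and we identify an operator $Z$ with the form $\la Zf,g\ra$. The Fourier transform is $\hat f(k)=\int e^{-ik\cdot x}f(x)\,dx$.

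We denote by $\Hy_R$ the hyperbolic space of curvature $-R^{-2}$, so that $\Hy=\Hy_1$. We use freely the diamagnetic inequality $|d|f||\le|Df|$. It gives $\|f\|_6\lesssim\|Df\|_2$ and $D^*D\ge R^{-2}$ on $\Hy_R$.

\subsection{Useful lemmas}
The first lemma is the usual solution formula for the Sylvester equation.

\begin{lem}\label{lem:syl}
For $j=1,2$, let $\Omega_j\ge1$ be self-adjoint, and let $\|f\|_{j,\sigma}=\|p_j(\Omega_j)\Omega_j^\sigma f\|$, where $p_j$ lies between two positive constants. Define
\[
\cS(Z)=\int_0^\infty e^{-l\Omega_2}Ze^{-l\Omega_1}\,dl .
\]
If $|\la Zf,g\ra|\le\|f\|_{1,\sigma}\|g\|_{2,\sigma'}$ and $0<\nu<1$, then
\[
|\la\cS(Z)f,g\ra|\le C_\nu\|f\|_{1,\sigma-\nu}\|g\|_{2,\sigma'-1+\nu}.
\]
Moreover, $Y=\cS(\Omega_2Y+Y\Omega_1)$ for every form $Y$ which is bounded in a pair of these norms.
\end{lem}
\begin{proof}
By the spectral theorem, $\int_0^\infty l^{2\nu-1}\|e^{-l\Omega_1}f\|_{1,\sigma}^2\,dl=C_\nu\|f\|_{1,\sigma-\nu}^2$. The same holds for $g$ with $1-\nu$ in place of $\nu$, and the Cauchy--Schwarz inequality gives the bound. For the last claim, integrate the derivative of $e^{-l\Omega_2}Ye^{-l\Omega_1}$.
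\end{proof}

The second lemma handles the collinear singularity of the normal form. Its angular part is a case of the bilinear fractional integral estimate of Kenig and Stein \cite{KS}.

\begin{lem}\label{lem:tri}
For $k,k'\in\R^3$, let $\lambda=\max(|k|,|k'|)$, and let $\vartheta$ be the angle between $k$ and $k'$. Suppose that $\sigma_0\le0$, $\sigma_1,\sigma_2\le1$ and $\sigma_0+\sigma_1+\sigma_2=\frac12$. Then for $F,f,g\ge0$,
\[
\iint\frac{\lambda}{\la\lambda\ra^2\vartheta}F(k+k')f(k)g(k')\,dk\,dk'
\lesssim\|\la k\ra^{\sigma_0}F\|_2\,\big\||k|\la k\ra^{\sigma_1-1}f\big\|_2\,\big\||k|\la k\ra^{\sigma_2-1}g\big\|_2 .
\]
\end{lem}
\begin{proof}
First let $f$ and $g$ be supported in $|k|\sim\lambda$ and $|k'|\sim\mu$, where now $\mu\le\lambda$ belong to $2^{\mathbb Z}$. We claim that
\begin{equation}\label{dyadic}
\iint\vartheta^{-1}F(k+k')f(k)g(k')\lesssim\mu^{3/2}(\lambda/\mu)^{1/3}\|F\|_2\|f\|_2\|g\|_2 .
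\end{equation}
On $\{\vartheta\ge1/10\}$ this is Young's inequality. On the complement we may assume, after a finite partition and a rotation, that $k=r(p,1)$ and $k'=r'(q,1)$ with $p,q$ in the unit disc of $\R^2$. Then $\vartheta\sim|p-q|$, $dk=r^2\,dr\,dp$, and
\[
k+k'=(r+r')(b,1),\qquad b=(1-\nu)p+\nu q,\qquad \nu=\frac{r'}{r+r'}\sim\frac\mu\lambda,\quad 1-\nu\sim1.
\]
Put $f_r(p)=f(r(p,1))$, and similarly for $F$ and $g$. Write $Ffg=(Ff)^{1/2}(fg)^{1/2}(gF)^{1/2}$, and use H\"older's inequality with exponents $(3,3,3)$ for the measure
\[
\frac{dp\,dq}{|p-q|}=\frac1\nu\frac{dp\,db}{|p-b|}=\frac1{1-\nu}\frac{db\,dq}{|b-q|}.
\]
Apply to each factor the Hardy--Littlewood--Sobolev inequality on $L^{4/3}(\R^2)\times L^{4/3}(\R^2)$. This gives
\[
\iint F_{r+r'}(b)f_r(p)g_{r'}(q)\frac{dp\,dq}{|p-q|}\lesssim\nu^{-1/3}\|F_{r+r'}\|_2\|f_r\|_2\|g_{r'}\|_2 .
\]
Integrating against $r^2r'^2\,dr\,dr'$ and using Cauchy--Schwarz, first in $r$ and then in $r'$, we obtain \eqref{dyadic}.

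Now insert the weights. Since $\la k+k'\ra^{-\sigma_0}\lesssim\la\lambda\ra^{-\sigma_0}$, the constant for the block $(\lambda,\mu)$ is at most a multiple of
\[
\la\lambda\ra^{\sigma_2-3/2}\la\mu\ra^{1-\sigma_2}\mu^{1/6}\lambda^{1/3}\le(\mu/\lambda)^{1/6}.
\]
The blocks with $\mu>\lambda$ are symmetric, and Schur's test completes the proof.
\end{proof}

The third lemma turns a dissipation estimate into strong convergence. The combination of a phase integrated along rays with the pseudo-conformal dissipation appears in the work of Georgiev and Ozawa \cite{GO} on the nonlinear Schr\"odinger equation. They obtain strong convergence from a sharp $L^\infty$ decay bound. Such a bound is not available here, and we use a truncation instead.

\begin{lem}\label{lem:conv}
On $\R^3$ or $\Hy$, let $A(\tau)$, $\tau\ge\tau_0\ge0$, be smooth real one-forms such that $e^{-\tau/2}\|A\|_{L^2(\cK)}\in L^2(d\tau)$ for every compact set $\cK$. Put $D=d+iA$ and
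\[
[g]=e^{-\tau/2}\|Dg\|_2+e^{-\tau/6}\|g\|_2 .
\]
Let $z\in C^1([\tau_0,\infty);L^2)$ be bounded in $L^2$. Suppose that, for some $\mu\in L^2(d\tau)$,
\[
[z]\le\mu(\tau),\qquad |\la\dot z,g\ra|\le\mu(\tau)[g]\quad\text{whenever }[g]<\infty .
\]
Then $z(\tau)$ converges in $L^2$ as $\tau\to\infty$.
\end{lem}
\begin{proof}
For $g\in C_c^\infty$ we have $[g]\in L^2(d\tau)$, so $z(\tau)$ converges weakly. It remains to show that the orbit is precompact. We use the following elementary fact three times. If $q_n(\tau)\to0$ for each $\tau$, and $|\dot q_n|$ is bounded by an integrable function independent of $n$, then $q_n\to0$ uniformly on $[\tau_0,\infty)$.

(i) \emph{Tightness.} Let $q_n=\int\psi_n|z|^2$, where $\psi_n=\min(1,(\operatorname{dist}(\cdot,o)-n)_+)$ and $o$ is a fixed point. Then $|\dot q_n|\le2\mu[\psi_nz]\lesssim\mu^2$, so $q_n\to0$ uniformly.

(ii) \emph{No concentration.} Let $q_n=\int(|z|-n)_+^2$. Then $\dot q_n=2\re\la\dot z,g\ra$ with $g=(1-n/|z|)_+z$. The map $z\mapsto g$ is $1$-Lipschitz and commutes with phase rotations, so $|Dg|\le|Dz|$. Hence $|\dot q_n|\le2\mu^2$, and $q_n\to0$ uniformly.

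(iii) \emph{No oscillation.} Let $\beta(z)=z(1+|z|^2/n^2)^{-1/2}$, and let $\psi$ be a real smooth cut-off with compact support $\cK$. By (i) and (ii), the function $p=\psi\beta(z)$ is as close to $z$ in $L^\infty_\tau L^2$ as we wish, for suitable $n$ and $\psi$. Fix $n$ and $\psi$, and allow constants to depend on them. For $l>0$ let $q_l=\la(1-e^{l\Delta})p,p\ra$. Then
\[
\dot q_l=2\re\la\dot z,g\ra,\qquad g=\beta'(z)^{\mathrm T}\psi\,(1-e^{l\Delta})p,
\]
where $\beta'$ is the real Jacobian matrix. We have $(1+|z|)(|\beta'(z)|+|\beta''(z)|)\lesssim1$ and $|dz|\le|Dz|+|A||z|$. The heat semigroup increases neither $\|p\|_\infty$ nor $\|dp\|_2$. Therefore $g$ is bounded, is supported in $\cK$, and satisfies
\[
\|Dg\|_2\lesssim\|Dz\|_2+\|A\|_{L^2(\cK)}+1,
\]
uniformly in $l$. So $|\dot q_l|$ has an integrable majorant independent of $l$. It follows that $\|p-e^{l\Delta}p\|_2^2\le q_l\to0$ as $l\to0$, uniformly in $\tau$. By Rellich's theorem the set $\{p(\tau)\}$ is precompact in $L^2$, and hence so is $\{z(\tau)\}$.
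\end{proof}

\subsection{Some known results}

The first statement combines the global existence theorems of \cite{EM,KM} with finite speed of propagation. See also the appendix of \cite{BMS} for the mass term.

\begin{lem}\label{lem:gwp}
The problem \eqref{MKG}--\eqref{data} has a unique global smooth solution of finite energy, and
\begin{equation}\label{energy}
2\sum_\pm\|\phi^\eps_\pm\|_2^2+\eps^2\big(\|D\phi^\eps\|_2^2+\|E\|_2^2+\|B\|_2^2\big)
\end{equation}
is conserved. For $|x|\ge r_0+|t|/\eps$ we have $\phi^\eps=0$, $B=0$ and $E=\nabla\Delta^{-1}\im(\bar\varphi_0\varphi_1)$.
\end{lem}

The next statement is contained in \cite[Theorems 1 and 2]{BMS}. There the labels $\pm$ are reversed, the convergence is in $H^1$, and the splitting is made with $(1-\eps^2\Delta)^{-1/2}\eps^2D_t\phi^\eps$. The latter is bounded in $H^1$, so it differs from $\eps^2D_t\phi^\eps$ by $O(\eps)$ in $L^2$.

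\begin{lem}\label{lem:local}
The system \eqref{SP} has a unique global solution, and $\|v_\pm(t)\|_2$ are conserved. For each $T<\infty$, as $\eps\to0$,
\[
\sup_{0\le t\le T}\Big(\|e^{\mp it/\eps^2}\phi^\eps_\pm-v_\pm\|_2+\|A_0^\eps-V\|_{\dot H^1}\Big)\to0,\qquad \sup_{0\le t\le T}\|A^\eps\|_{\dot H^1}=O(1).
\]
\end{lem}

We write $\mathfrak m=\sum_\pm\|v_\pm\|_2^2=\frac12(\|\varphi_0\|_2^2+\|\varphi_1\|_2^2)$ for the total mass.

Finally, we recall the div-curl estimate \cite[Chapter I, \S3]{GR}. If $\mathbf A$ is a divergence-free field on a ball of $\R^3$ and is tangent to the boundary, then
\begin{equation}\label{gaffney}
\|\mathbf A\|_6\lesssim\|\curl\mathbf A\|_2 .
\end{equation}
By scaling, the constant does not depend on the radius.

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

In this section all implicit constants are absolute.

\subsection{Energy identities and rescaling}\label{sec:rescale}

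The time derivative of $D^*D$ is the symmetric operator $W=2iE\cdot D+i\dv E$, that is,
\begin{equation}\label{W}
\la Wf,g\ra=i\int E\cdot\big(\bar g\,Df-f\,\overline{Dg}\big).
\end{equation}
The Maxwell equations give $\partial_\tau\|F\|_2^2=-\la Ww,w\ra$. There is no flux at infinity, since $F$ is bounded in $L^2$ locally in time. As $\cE=\|\dot w\|_2^2+\|\Omega w\|_2^2+\|F\|_2^2$, we find
\begin{equation}\label{dE}
\dot\cE=2m\dot m\|w\|_2^2 .
\end{equation}
It follows by a direct computation that
\begin{equation}\label{cH}
\cH=m^{-1}\big(\cE+\re\la\dot w,w\ra+\tfrac12\|w\|_2^2\big)
\end{equation}
satisfies $m\dot\cH=-2\|\Lambda w\|_2^2-\frac12\|w\|_2^2-\|F\|_2^2\le0$. Since $\cH\sim\cE/m=N+G/m$, we already have
\begin{equation}\label{Nbound}
\sup_{\tau\ge\tau_0}N(\tau)\lesssim G(\tau_0)+N(\tau_0).
\end{equation}
The main step is the following estimate on a single dyadic interval of $m$.

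\begin{lem}\label{lem:step}
Let $R$ be sufficiently large and $\delta$ sufficiently small. If $G+N\le\delta$ on $[\log R,\tau_1]$, where $\tau_1\le\log(2R)$, then
\[
G(\tau_1)+\frac12\int_{\log R}^{\tau_1}K\,d\tau\le G(\log R)+C\delta R^{-1/6}.
\]
\end{lem}

To prove it, we rescale. We multiply lengths by $R$, write $\tau=\log R+t/R$, replace $w$ by $w/R$, and leave the one-form $A$ unchanged. Then \eqref{H} holds on $\Hy_R$, with dots denoting $\partial_t$ and
\[
\Lambda^2=D^*D-R^{-2},\qquad m=e^{t/R}\in[1,2].
\]
The definitions \eqref{NG} and the identities \eqref{W}, \eqref{dE} keep their form. The quantities $\cE,G,K$ are divided by $R$, and $N$ is unchanged. We work in these variables until the lemma is proved. Put
\[
h=\delta/R,\qquad L=R^{2/3},
\]
and define
\[
\|f\|_{H^\sigma}=\|\Omega^\sigma f\|_2,\qquad \|f\|_{X^\sigma}=\|(\Lambda^2+L^{-2})^{1/2}\Omega^{\sigma-1}f\|_2 .
\]
Then $\|f\|_{X^\sigma}\le\|f\|_{H^\sigma}$ and $\|f\|_{X^1}\sim\|Df\|_2+L^{-1}\|f\|_2$. The hypothesis and \eqref{coercive} give
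\begin{equation}\label{apriori}
\|F\|_2^2+\sum_\pm\|w_\pm\|_{X^1}^2\lesssim h .
\end{equation}
Since $\Lambda^2\Omega^{-1}\le2(\Omega-m)$, the dissipation controls half a derivative less:
\begin{equation}\label{kappa}
\kappa:=\sum_\pm\|w_\pm\|_{X^{1/2}}^2\lesssim\min\big(h,\ K+\delta L^{-2}\big).
\end{equation}

\subsection{Positive and negative waves}

For a regular solution, $W$ is bounded from $H^1$ to $L^2$, continuously in time. So the domains of $\Omega$ and $\Omega^2$ do not depend on $t$. By the formula
\[
\Omega(t)-\Omega(t')=\int_0^\infty e^{-l\Omega(t)}\big(\Omega(t)^2-\Omega(t')^2\big)e^{-l\Omega(t')}\,dl,
\]
$\Omega:H^1\to L^2$ is strongly continuously differentiable, and
\begin{equation}\label{dOmega}
\dot\Omega=R^{-1}m^2\Omega^{-1}+Q,\qquad Q=\cS(W).
\end{equation}
From the equation for $w$ we obtain
\begin{equation}\label{wpm}
\dot w_\pm=\pm i\Omega w_\pm\mp\tfrac12\Omega^{-1}\dot\Omega(w_+-w_-).
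\end{equation}
Hence the diagonal terms cancel in $\dot N$:
\[
\dot N=\sum_\pm\la\dot\Omega w_\pm,w_\pm\ra-\la\dot\Omega(w_+-w_-),w_+-w_-\ra=2\re\la\dot\Omega w_+,w_-\ra .
\]
Together with \eqref{dE} and $\sqrt2\,w=w_++w_-$, this yields
\begin{equation}\label{dG}
\dot G+\frac KR=\frac{2m^2}{R}\re\la(1-m\Omega^{-1})w_+,w_-\ra-2m\re\la Qw_+,w_-\ra .
\end{equation}
We shall write both terms on the right as time derivatives, up to acceptable errors.

\subsection{Comparison with the flat operator}

Choose a maximal $L$-separated set $\{x_\alpha\}$ in $\Hy_R$. Choose smooth functions $\chi_\alpha\ge0$, supported within distance $2L$ of $x_\alpha$, such that $\sum_\alpha\chi_\alpha^3=1$ and $|\nabla^j\chi_\alpha|\lesssim L^{-j}$ for $j\le2$. Around $x_\alpha$ we use the Poincar\'e ball coordinates, in which the metric is $a^2|dx|^2$ with $a=(1-|x|^2/(4R^2))^{-1}$. The balls $\mathcal B_\alpha=\{|x|<3L\}$ have bounded overlap, and on them
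\begin{equation}\label{metric}
|a-1|\lesssim L^{-1},\qquad|\nabla a|\lesssim L^{-2}.
\end{equation}
In a chart, $\nabla$, $\Delta$, the dot product and the Lebesgue norms are the Euclidean ones.

Let $\mathbf A$ and $\mathbf E$ be the coordinate components of $A$ and $E$, and let $\mathbf B=\nabla\times\mathbf A$. Let $\nabla\theta_\alpha$ be the orthogonal projection of $\mathbf A$ onto gradients in $L^2(\mathcal B_\alpha)$, where $\theta_\alpha$ has mean zero. Then $\mathbf A_\alpha=\mathbf A-\nabla\theta_\alpha$ is divergence-free and tangent to the boundary, and $\nabla\dot\theta_\alpha$ is the projection of $-\mathbf E$. By \eqref{gaffney} and the Sobolev--Poincar\'e inequality,
\begin{equation}\label{gauge}
\|\mathbf A_\alpha\|_{L^6(\mathcal B_\alpha)}+\|\dot\theta_\alpha\|_{L^6(\mathcal B_\alpha)}+\|\nabla\dot\theta_\alpha\|_{L^2(\mathcal B_\alpha)}\lesssim h^{1/2}.
\end{equation}
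Define
\[
Jf=\big(\chi_\alpha e^{i\theta_\alpha}f\big)_\alpha ,
\]
which is a sequence of functions on $\R^3$. On such sequences we let $\Omega_0=(m^2-\Delta)^{1/2}$ act componentwise. We define their $H^\sigma$ and $X^\sigma$ norms as above, with $-\Delta$ in place of $\Lambda^2$ and with $\ell^2$ summation in $\alpha$.

\begin{lem}\label{lem:J}
The map $J$ is uniformly bounded on $X^\sigma$ for $0\le\sigma\le2$, and on $H^{1/2}$. Moreover, $J\Omega-\Omega_0J=Y_1+Y_2$, where
\begin{align}
\|Y_1f\|_2&\lesssim h^{1/2}\|f\|_{X^{1/2}},&\|Y_1f\|_{H^{1/2}}&\lesssim h^{1/2}\|f\|_{X^1},\label{Y1}\\
\|Y_2f\|_2&\lesssim L^{-1}\|f\|_{X^1},&\|Y_2f\|_{H^{1/2}}&\lesssim L^{-1}\|f\|_{X^{3/2}}.\label{Y2}
\end{align}
\end{lem}
\begin{proof}
Let $g=(Jf)_\alpha$. Since $g$ is supported in $\mathcal B_\alpha$ and $hL\le1$, we have $h^{1/2}\|g\|_3\lesssim\|g\|_6$. Therefore
\[
\|\mathbf A_\alpha g\|_2\lesssim\|g\|_6\lesssim\|(\nabla+i\mathbf A_\alpha)g\|_2\lesssim\|Df\|_{L^2(\mathcal B_\alpha)}+L^{-1}\|f\|_{L^2(\mathcal B_\alpha)} .
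\]
Thus $J$ is bounded on $X^1$. It is clearly bounded on $L^2$, hence on $X^0=X^1+L^2$, on $H^1=X^1\cap L^2$, and on $H^{1/2}$.

In the chart, $D^*D=-a^{-3}\sum_jD_j(aD_j\,\cdot\,)$. Commuting with $\chi_\alpha$ and using $\dv\mathbf A_\alpha=0$, we get
\begin{equation}\label{commute}
(J\Lambda^2f)_\alpha=-a^{-2}\Delta g+(Z_1f)_\alpha+(Z'f)_\alpha ,
\end{equation}
where
\[
(Z_1f)_\alpha=a^{-2}\big(|\mathbf A_\alpha|^2g-2i\mathbf A_\alpha\cdot\nabla g\big),\qquad
|(Z'f)_\alpha|\lesssim\big(L^{-1}|Df|+L^{-2}|f|\big)\mathbf 1_{\mathcal B_\alpha}.
\]
So $\|Z'f\|_2\lesssim L^{-1}\|f\|_{X^1}$. By \eqref{gauge} and the Sobolev inequality,
\begin{align*}
\|(Z_1f)_\alpha\|_{3/2}&\lesssim h^{1/2}\|\nabla g\|_2+h\|g\|_3\lesssim h^{1/2}\|g\|_{X^1},\\
\|(Z_1f)_\alpha\|_2&\lesssim h^{1/2}\|\nabla g\|_3+h\|g\|_6\lesssim h^{1/2}\|g\|_{X^{3/2}} .
\end{align*}
Insert the second bound in \eqref{commute}. Since $h$ is small, it can be absorbed, and $\|\Delta Jf\|_2\lesssim\|f\|_{X^2}$. So $J$ is bounded on $X^2$, and by interpolation on $X^\sigma$ for $0\le\sigma\le2$.

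By \eqref{commute}, $J\Omega^2-\Omega_0^2J=Z_1+Z_2$ with $Z_2=(1-a^{-2})\Delta J+Z'$. Since $L^{3/2}\subset H^{-1/2}$, the operator $Z_1$ maps $X^1\to H^{-1/2}$ and $X^{3/2}\to L^2$ with norm $O(h^{1/2})$. By \eqref{metric}, $Z_2$ maps $X^1\to H^{-1}$ and $X^2\to L^2$, and hence $X^{3/2}\to H^{-1/2}$, with norm $O(L^{-1})$. Finally, $Y=J\Omega-\Omega_0J$ satisfies $\Omega_0Y+Y\Omega=Z_1+Z_2$. We set $Y_j=\cS(Z_j)$ and apply Lemma \ref{lem:syl} with $\nu=\frac12$.
\end{proof}

Next we localize the field by setting $F_\alpha=(E_\alpha,B_\alpha)=(\chi_\alpha a\mathbf E,\chi_\alpha\mathbf B)$. For sequences $f,g$ we define
\[
\la W_0f,g\ra=\sum_\alpha i\int E_\alpha\cdot(\bar g_\alpha\nabla f_\alpha-f_\alpha\nabla\bar g_\alpha)\,dx,\qquad Q_0=\int_0^\infty e^{-l\Omega_0}W_0e^{-l\Omega_0}\,dl .
\]

\begin{lem}\label{lem:Q}
We have
\begin{align}
|\la Wf,g\ra|&\lesssim h^{1/2}\|f\|_{X^{5/4}}\|g\|_{X^{5/4}},\label{Wbound}\\
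|\la Qf,g\ra|&\lesssim h^{1/2}\|f\|_{X^{1/2}}\|g\|_{X^1},\label{Qbound}\\
\la Qw_+,w_-\ra&=\la Q_0Jw_+,Jw_-\ra+O\big(h\kappa+L^{-1}h^{3/2}\big).\label{Qflat}
\end{align}
\end{lem}
\begin{proof}
On $\R^3$ we have $\|\nabla f\|_{12/5}+\|f\|_{12}\lesssim\|f\|_{X^{5/4}}$. So $W_0$ satisfies \eqref{Wbound}, by H\"older's inequality. Insert $\sum_\alpha\chi_\alpha^3=1$ in \eqref{W}. The derivatives of $\chi_\alpha$ cancel, and we obtain the exact identity
\[
\la Wf,g\ra=\la W_0Jf,Jg\ra-2\sum_\alpha\int E_\alpha\cdot\mathbf A_\alpha\,(Jf)_\alpha\overline{(Jg)_\alpha}\,dx .
\]
H\"older's inequality with exponents $(2,6,6,6)$ bounds the last sum by $Ch\|f\|_{X^1}\|g\|_{X^1}$. This proves \eqref{Wbound}. Lemma \ref{lem:syl} with $\nu=\frac34$ then gives \eqref{Qbound}, both for $Q$ and for $Q_0$.

The form $P=Q-J^*Q_0J$ satisfies
\[
\Omega P+P\Omega=\big(W-J^*W_0J-Y_1^*Q_0J-J^*Q_0Y_1\big)-\big(Y_2^*Q_0J+J^*Q_0Y_2\big).
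\]
Use \eqref{Qbound} for $Q_0$ and the second bounds in \eqref{Y1} and \eqref{Y2}. The first bracket is then $O(h)$ on $X^1\times X^1$, and the second is $O(L^{-1}h^{1/2})$ on $X^{3/2}\times X^{3/2}$. By Lemma \ref{lem:syl} with $\nu=\frac12$,
\[
|\la Pf,g\ra|\lesssim h\|f\|_{X^{1/2}}\|g\|_{X^{1/2}}+L^{-1}h^{1/2}\|f\|_{X^1}\|g\|_{X^1}.
\]
With \eqref{apriori} this proves \eqref{Qflat}.
\end{proof}

The localized unknowns almost solve the free flat equations. Let $\mathcal M$ be the Maxwell operator on $\R^3$, given by $\mathcal M(E,B)=(\nabla\times B,-\nabla\times E)$.

\begin{lem}\label{lem:eq}
We have $\partial_tJw_\pm=\pm i\Omega_0Jw_\pm+r_\pm$ and $\partial_tF_\alpha=\mathcal MF_\alpha+j_\alpha+e_\alpha$, where
\[
\|r_\pm\|_{X^0}\lesssim h^{1/2}(\kappa^{1/2}+L^{-1}),\qquad\|j_\alpha\|_{H^{-1/2}}\lesssim h,\qquad\|e_\alpha\|_{H^{-1}}\lesssim L^{-1}h^{1/2}.
\]
\end{lem}
\begin{proof}
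By \eqref{wpm},
\[
r_\pm=\pm i(Y_1+Y_2)w_\pm\mp\tfrac12J\Omega^{-1}\dot\Omega(w_+-w_-)+i\big(\dot\theta_\alpha(Jw_\pm)_\alpha\big)_\alpha .
\]
The first term is estimated in $L^2$ by \eqref{Y1} and \eqref{Y2}. For the second we use \eqref{dOmega}. The part containing $R^{-1}$ is $O(R^{-1}h^{1/2})$ in $X^0$, and $\|\Omega^{-1}Qf\|_2\lesssim h^{1/2}\|f\|_{X^{1/2}}$ by \eqref{Qbound}. For the third term we split $w_\pm$ spectrally at $\Lambda=1$. This gives $Jw_\pm=f+g$ with $\|f\|_{X^1}+\|g\|_{H^{1/2}}\lesssim\kappa^{1/2}$. By \eqref{gauge}, $\|\dot\theta_\alpha g_\alpha\|_2\lesssim h^{1/2}\|g_\alpha\|_3\lesssim h^{1/2}\|g_\alpha\|_{H^{1/2}}$, and
\[
\|\dot\theta_\alpha f_\alpha\|_{X^0}\lesssim\|\nabla(\dot\theta_\alpha f_\alpha)\|_{3/2}+L^{-1}\|\dot\theta_\alpha f_\alpha\|_{3/2}\lesssim h^{1/2}\|f_\alpha\|_{X^1}.
\]

In the chart, the Maxwell equations read
\[
a\dot{\mathbf E}=\nabla\times(a^{-1}\mathbf B)-a\mathbf j,\qquad\dot{\mathbf B}=-\nabla\times\mathbf E,
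\]
where $\mathbf j$ denotes the components of $\im(w\overline{Dw})$. We take $j_\alpha=(-\chi_\alpha a\mathbf j,0)$, so that $\|j_\alpha\|_{3/2}\lesssim\|w\|_6\|Dw\|_2\lesssim h$. The first component of the remainder $e_\alpha$ is
\[
\nabla\times\big(\chi_\alpha(a^{-1}-1)\mathbf B\big)-a^{-1}\nabla\chi_\alpha\times\mathbf B,
\]
and the second is $\nabla\times(\chi_\alpha(a-1)\mathbf E)+\nabla\chi_\alpha\times\mathbf E$. Both are $O(L^{-1}h^{1/2})$ in $H^{-1}$, by \eqref{metric}.
\end{proof}

\subsection{The normal form}

Let $\omega=(m^2+|k|^2)^{1/2}$, $\omega'=(m^2+|k'|^2)^{1/2}$ and $\xi=-k-k'$. For the component $\alpha$,
\[
\la Q_0f,\bar g\ra=(2\pi)^{-6}\iint\frac{k'-k}{\omega+\omega'}\cdot\widehat{E_\alpha}(\xi)\,\hat f(k)\hat g(k')\,dk\,dk' .
\]
The symbol $\mathcal M(\xi)$ is a skew-Hermitian $6\times6$ matrix. It vanishes on the fields parallel to $\xi$, and it has eigenvalues $\pm i|\xi|$ on the transversal fields. Since $\omega+\omega'>|\xi|$, we may define the row vector
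\[
\mathfrak t(k,k')=\Big(\frac{k'-k}{\omega+\omega'},\,0\Big)\big(i(\omega+\omega')+\mathcal M(\xi)\big)^{-1}
\]
and the trilinear form
\[
\cT(F,f,g)=(2\pi)^{-6}\iint\mathfrak t(k,k')\hat F(\xi)\,\hat f(k)\hat g(k')\,dk\,dk' .
\]
By construction,
\begin{equation}\label{homological}
\cT(\mathcal MF_\alpha,f,g)+\cT(F_\alpha,i\Omega_0f,g)+\cT(F_\alpha,f,i\Omega_0g)=\la Q_0f,\bar g\ra .
\end{equation}

\begin{lem}\label{lem:T}
For $\sigma_0,\sigma_1,\sigma_2$ as in Lemma \ref{lem:tri},
\[
|\cT(F,f,g)|+|(\partial_m\cT)(F,f,g)|\lesssim\|F\|_{H^{\sigma_0}}\|f\|_{X^{\sigma_1}}\|g\|_{X^{\sigma_2}} .
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:tri}, it suffices to show that $|\mathfrak t|+|\partial_m\mathfrak t|\lesssim\lambda\la\lambda\ra^{-2}\vartheta^{-1}$. The component of $k'-k$ along $\xi$ contributes $O(\lambda\la\lambda\ra^{-2})$ to $\mathfrak t$. So does the transversal component if $|\xi|\le\frac12(\omega+\omega')$. Otherwise $|\xi|\sim\lambda\sim\la\lambda\ra$. The transversal component has length $2|k||k'|\sin\vartheta/|\xi|$, and
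\[
2(\omega+\omega')(\omega+\omega'-|\xi|)\ge(\omega+\omega')^2-|\xi|^2\ge2|k||k'|(1-\cos\vartheta).
\]
So it contributes at most $2\sin\vartheta/(|\xi|(1-\cos\vartheta))\lesssim(\lambda\vartheta)^{-1}$. The same bounds hold for $\partial_m\mathfrak t$, because
\[
\partial_m(\omega+\omega')=\frac m\omega+\frac m{\omega'}\lesssim(\omega-|k|)+(\omega'-|k'|)\le\omega+\omega'-|\xi| .\qedhere
\]
\end{proof}

We now define the cubic correction
\[
\mathcal C(t)=\sum_\alpha\cT\big(F_\alpha,(Jw_+)_\alpha,\overline{(Jw_-)_\alpha}\big).
\]
In all sums over $\alpha$ we estimate the first argument in $\ell^\infty$ and the other two in $\ell^2$. Lemma \ref{lem:T} gives $|\mathcal C|\lesssim h^{3/2}$.

Differentiate $\mathcal C$ using Lemma \ref{lem:eq}. Both $Jw_+$ and $\overline{Jw_-}$ evolve by $i\Omega_0$ to leading order, so by \eqref{homological} the leading terms add up to $\la Q_0Jw_+,Jw_-\ra$. We estimate the other terms by Lemma \ref{lem:T}, \eqref{apriori} and \eqref{kappa}, as follows.
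\[
\begin{array}{c|c|c}
\text{term containing}&(\sigma_0,\sigma_1,\sigma_2)&\text{bound}\\ \hline
r_+\ \text{or}\ \overline{r_-}&(0,0,\frac12)\ \text{or}\ (0,\frac12,0)&h\kappa+L^{-1}h^{3/2}\\[2pt]
j_\alpha&(-\frac12,\frac12,\frac12)&h\kappa\\[2pt]
e_\alpha&(-1,\frac34,\frac34)&L^{-1}h^{3/2}\\[2pt]
\dot m\,\partial_m\cT&(0,0,\frac12)&R^{-1}h^{3/2}
\end{array}
\]
Together with \eqref{Qflat} and $|\dot m\,\mathcal C|\lesssim R^{-1}h^{3/2}$, this shows that
\begin{equation}\label{cubic}
m\la Qw_+,w_-\ra=\partial_t(m\,\mathcal C)+O\big(h\kappa+L^{-1}h^{3/2}\big).
\end{equation}

\subsection{End of the proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
It remains to treat the quadratic term in \eqref{dG}. Let
\[
\Gamma=m^2\Omega^{-1}-m^3\Omega^{-2},\qquad q=\im\la\Gamma w_+,w_-\ra .
\]
Since $0\le\Gamma\lesssim\Lambda^2$, we have $|q|\lesssim h$. Differentiate $q$ using \eqref{wpm}, \eqref{dOmega} and $\partial_t\Omega^{-1}=-\Omega^{-1}\dot\Omega\Omega^{-1}$. The terms $\pm i\Omega w_\pm$ contribute $2\re\la\Gamma\Omega w_+,w_-\ra$. In the terms containing $Q$, this operator is evaluated on bounded functions of $\Omega$ applied to $w_\pm$, so they are $O(h^{3/2})$ by \eqref{Qbound}. The remaining terms are $R^{-1}$ times the operators
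\[
m^2\Omega^{-2}\Gamma\qquad\text{and}\qquad2m^2\Omega^{-1}-3m^3\Omega^{-2}-m^4\Omega^{-3}+2m^5\Omega^{-4},
\]
evaluated on $w_\pm$. Both operators vanish at $\Omega=m$ and hence are $O(\Lambda^2)$. So these terms are $O(h/R)$. Combining this with \eqref{dG} and \eqref{cubic}, we obtain
\[
\partial_t\big(RG-q+2Rm\re\mathcal C\big)+K=O\big(\delta\kappa+RL^{-1}h^{3/2}+R^{-1}h\big).
\]
We integrate over the time interval, whose length is less than $R$, and use \eqref{kappa}. The term $C\delta\int K\,dt$ is absorbed on the left. The other errors, including the boundary terms, are bounded by a multiple of
\[
\delta^2RL^{-2}+R^2L^{-1}h^{3/2}+h+Rh^{3/2}\lesssim\delta R^{-1/6}.
\]
When we undo the rescaling, $RG$ becomes $G$ and $K\,dt$ becomes $K\,d\tau$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By \eqref{Nbound}, $N\lesssim\delta$ for all time. Suppose that $G\le3\delta$ on $[\tau_0,\tau_1]$. We apply Lemma \ref{lem:step} with $R=2^ne^{\tau_0}$, $n\ge0$, and with $C\delta$ in place of $\delta$. Summing in $n$ gives
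\[
G(\tau_1)+\frac12\int_{\tau_0}^{\tau_1}K\,d\tau\le\delta+C\delta R_0^{-1/6}\le2\delta,
\]
if $R_0$ is large. Since $G$ is continuous, this bound holds for all $\tau_1\ge\tau_0$.
\end{proof}

\section{Hyperboloidal profiles and modified scattering}\label{sec:scatter}

From now on, constants may depend on the data, through the quantities listed in Theorem \ref{thm:scatter}.

\subsection{The limit system}

For small solutions of the Hartree equation, modified scattering goes back to Hayashi and Naumkin \cite{HN}. We need the following $L^2$ statement for two species.

\begin{lem}\label{lem:SP}
The limits $z_{\pm,\infty}=\lim_{t\to\infty}z_\pm(t)$ exist in $L^2(\R^3)$.
\end{lem}
\begin{proof}
In this proof let $\tau=\log(1+t)$. Regard $f_\pm=e^{-i\Theta}z_\pm$ and $U=(1+t)V$ as functions of $(\tau,y)$. Then \eqref{SP} becomes
\[
\pm2i(\partial_\tau+iU)f_\pm=e^{-\tau}\Delta f_\pm,\qquad\Delta U=|f_+|^2-|f_-|^2,
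\]
and $\partial_\tau\Theta=U$. The energy identity for this system is the pseudo-conformal law
\begin{equation}\label{pc}
\frac d{d\tau}\Big(e^{-\tau}\sum_\pm\|\nabla f_\pm\|_2^2+\|\nabla U\|_2^2\Big)=-e^{-\tau}\sum_\pm\|\nabla f_\pm\|_2^2 .
\end{equation}
As usual, the $H^1$ bound propagates all higher Sobolev norms on finite intervals. Put $A=-d_y\Theta$. By \eqref{pc}, $\|A\|_2\lesssim\tau$, and $e^{-\tau/2}\|Dz_\pm\|_2=e^{-\tau/2}\|\nabla f_\pm\|_2$ belongs to $L^2(d\tau)$. Since $\partial_\tau z_\pm=\pm\frac i2e^{-\tau}D^*Dz_\pm$, Lemma \ref{lem:conv} applies.
\end{proof}

\subsection{Reduction to hyperbolic space}

We pass to unit light speed by setting
\[
X^0=\frac{1+t}{\eps^2},\qquad X=\frac x\eps,\qquad\Phi=\eps^2e^{i\Theta^\eps}\phi^\eps,\qquad(\mathsf E,\mathsf B)=\eps^3(E,B).
\]
Let $\sD$ be the covariant derivative of the connection $A_0^\eps\,dt+\eps A^\eps\cdot dx-d\Theta^\eps$. Then $(\Phi,\mathsf E,\mathsf B)$ solves \eqref{MKG} with $\eps=1$, and the connection vanishes along the rays. Put
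\[
\rho=e^\tau=\big((X^0)^2-|X|^2\big)^{1/2}=s/\eps^2,\qquad\rho_0=e^{\tau_0}=\eps^{-2}.
\]
The Minkowski metric is $\rho^2(-d\tau^2+g_{\Hy})$. Here $\eps y$ is the Klein coordinate on $\Hy$, so the volume element of $\Hy$ is $\eps^3\gamma^4\,dy$. Let $w=\rho\Phi$. In these coordinates $\sD^\mu\sD_\mu=-\partial_\rho^2-3\rho^{-1}\partial_\rho-\rho^{-2}D^*D$, and the Maxwell equations are conformally invariant. Hence $w$ and the restriction of the connection to $\Hy$ solve \eqref{H} for $\tau\ge\tau_0$, with $m=\rho$.

This solution is regular if $\eps r_0\le\frac12$. Indeed, on $\{|x|\le r_0+t/\eps\}$ we have $1+t\le2s^2$, so $w$ has compact support for bounded $\tau$. Outside this set the field is the static field of Lemma \ref{lem:gwp}. For $|x|\ge2r_0$, the radial part of the static field is $O(|x|^{-2})$ and its angular part is $O(|x|^{-3})$. A radial boost changes only the angular part, so
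\begin{equation}\label{exterior}
|E_\Sigma|+|B_\Sigma|\lesssim|x|^{-2}+\gamma|x|^{-3}.
\end{equation}
For fixed $\eps$ and bounded $\tau$ this is $O(\gamma^{-2})$ as $\gamma\to\infty$, and $\gamma^{-2}\in L^2(\Hy)$.

\subsection{The initial hyperboloid}

\begin{lem}\label{lem:initial}
For small $\eps$ we have $G(\tau_0)+N(\tau_0)\lesssim\eps$ and $\cH(\tau_0)\le2\mathfrak m\eps+C\eps^2$.
\end{lem}
\begin{proof}
All the quantities are gauge invariant, so in this proof we use the gauge in which $\sD_0=\partial_0$ and which agrees with \eqref{data} at $t=0$. Let $T=X^0-\rho_0$. On the cap $\Sigma_1\cap\{|x|\le2r_0\}$ we have $0\le T\le2r_0^2$, and the cap has slope $O(\eps)$. The rest of $\Sigma_1$ lies in the static region, since its boundary does and $\Sigma_1$ is spacelike. There $\Phi=0$. The volume element of $\Sigma_1$ is $\gamma^{-1}dX$ with $\gamma\le1+\eps|x|$, so by \eqref{exterior} the field energy outside the cap is $O(\eps^3)$ in the present units.

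On the cap we compare $\Phi$ with
\[
\Phi_*=\eps^2\varphi_0(\eps X)\cos T+\eps^2\varphi_1(\eps X)\sin T .
\]
Let $r=\Phi-\Phi_*$, and let $\sD$ stand for the spatial gradient. Then $\partial_T^2r+r=\sD\cdot\sD\Phi$. The density $e=|\partial_Tr|^2+|r|^2+|\sD\Phi|^2+|\mathsf E|^2+|\mathsf B|^2$ satisfies
\begin{equation}\label{modulated}
\partial_Te=2\dv\big(\re(\overline{\partial_Tr}\,\sD\Phi)-\mathsf E\times\mathsf B\big)+2\re\big(\overline{\sD\Phi}\cdot\sD\partial_T\Phi_*\big),
\end{equation}
and $\int e\,dX\lesssim\eps^3$ at $T=0$. The time derivative of the potential is $-\mathsf E$, so
\[
|\sD\Phi_*|+|\sD\partial_T\Phi_*|\lesssim\big(|\sD\Phi|+|\sD\partial_T\Phi|\big)\big|_{T=0}+\eps^2\int_0^T|\mathsf E|\,dT' .
\]
The first term on the right is $O(\eps^{3/2})$ in $L^2$. By Gronwall's inequality, $\int e\,dX\lesssim\eps^3$ for $T\le2r_0^2$. Hence the supremum of the left side over these $T$ is also $O(\eps^{3/2})$ in $L^2(dX)$. Extend the cap horizontally to a graph over $\R^3$, and integrate \eqref{modulated} below this graph. The flux in \eqref{modulated} is bounded by $e$ and the slope is small, so the integral of $e$ over the cap is $O(\eps^3)$.

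On the cap, the normal and tangent directions differ from the coordinate directions by $O(\eps)$. Also, $|\Phi_*|^2+|\partial_T\Phi_*|^2$ is independent of $T$ and has integral $2\mathfrak m\eps$. Let $p$ be the restriction of $\partial_T\Phi_*$ to the hyperboloid, which is $\Hy_{\rho_0}$. We conclude that, in $L^2(\Hy_{\rho_0})$,
\begin{equation}\label{cap}
\|D\Phi\|_2+\|F\|_2+\|\Phi-\Phi_*\|_2+\|\sD_\rho\Phi-p\|_2+\|Dp\|_2\lesssim\eps^{3/2}.
\end{equation}
In the rescaled variables of Section \ref{sec:rescale} with $R=\rho_0$, we have $m=1$, $w=\Phi$ and $\dot w=\sD_\rho\Phi+\eps^2\Phi$ on this hyperboloid. Since $1-\Omega^{-1}\le\min(1,\Lambda^2)$, the rescaled $G$ is at most
\[
\|Dw\|_2^2+2\|Dp\|_2^2+2\|\dot w-p\|_2^2+\|F\|_2^2\lesssim\eps^3 .
\]
Thus $G(\tau_0)\lesssim\rho_0\eps^3=\eps$. By \eqref{cH} and \eqref{cap},
\[
\cH(\tau_0)=\|\Phi\|_2^2+\|\sD_\rho\Phi\|_2^2+O(\eps^3)\le2\mathfrak m\eps+C\eps^2 .
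\]
Finally, $N\lesssim\cH$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:scatter} (1) and (2)}

By Lemma \ref{lem:initial}, Proposition \ref{prop:key} applies with $\delta=C\eps$ for $\eps\le\eps_0$. With norms on $\Hy$, it gives
\begin{equation}\label{global}
\sup_{\tau\ge\tau_0}\big(\|Dw\|_2^2+\|F\|_2^2+G+N\big)+\int_{\tau_0}^\infty K\,d\tau\lesssim\eps .
\end{equation}
The integral in part (1) equals $\eps^{-3}\rho^{-1}(\|Dw\|_2^2+\|F\|_2^2)$, which is $O(s^{-1})$. This proves (1).

For (2), let $u=\rho^{3/2}\Phi$. It satisfies $\partial_\rho^2u+u+\rho^{-2}(\Lambda^2+\frac14)u=0$. Define
\[
\zeta_\pm=\tfrac12e^{\mp i(\rho-\rho_0)}(u\mp i\partial_\rho u),\qquad\tilde\zeta_\pm=\rho^2\Omega^{-2}\zeta_\pm .
\]
Then $u=\sum_\pm e^{\pm i(\rho-\rho_0)}\zeta_\pm$. By \eqref{cH} and the monotonicity of $\cH$,
\begin{equation}\label{zetamass}
2\sum_\pm\|\zeta_\pm\|_2^2=\|u\|_2^2+\|\partial_\rho u\|_2^2\le\cH(\tau_0).
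\end{equation}
Using $\partial_\tau\Omega^2=2\rho^2+W$, we compute
\begin{equation}\label{zetaeq}
\partial_\tau\tilde\zeta_\pm=\pm\frac i{2\rho}\big(\Lambda^2+\tfrac14\big)\big(\tilde\zeta_\pm+e^{\mp2i(\rho-\rho_0)}\tilde\zeta_\mp\big)+2\Lambda^2\Omega^{-2}\tilde\zeta_\pm-\Omega^{-2}W\tilde\zeta_\pm .
\end{equation}

We check the hypotheses of Lemma \ref{lem:conv} for $\tilde\zeta_\pm$. Fix $\tau$, and use the rescaling and the notation of Section \ref{sec:rescale} with $R=\rho$. We identify $L^2(\Hy)$ with $L^2(\Hy_R)$ by the unitary map $f\mapsto R^{-3/2}f$. Then $u$ and $\partial_\rho u$ become the rescaled $w$ and $\dot w+w/(2R)$, and $[g]\sim R^{1/2}\|g\|_{X^1}$. Hence
\[
\|\tilde\zeta_\pm\|_{X^{3/2}}\lesssim\kappa^{1/2},\qquad\|\zeta_\pm-\tilde\zeta_\pm\|_2=\|\Lambda^2\Omega^{-2}\zeta_\pm\|_2\lesssim h^{1/2}\lesssim\rho^{-1/2}.
\]
The operators $\Lambda^2$, $\Omega^2$ and $W$ in \eqref{zetaeq} are $R^2$, $R^2$ and $R^3$ times their rescaled versions. Using \eqref{Wbound} for the last term, we obtain
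\[
|\la\partial_\tau\tilde\zeta_\pm,g\ra|\lesssim R\kappa^{1/2}\|g\|_{X^1}\lesssim(R\kappa)^{1/2}[g],\qquad[\tilde\zeta_\pm]\lesssim(R\kappa)^{1/2}.
\]
In the original variables, \eqref{kappa} gives $R\kappa\lesssim K(\tau)+e^{-\tau/3}$, which is integrable by \eqref{global}. Also, since $\dot A=-E$ is bounded in $L^2(\Hy)$, the norms $\|A\|_{L^2(\cK)}$ grow at most linearly in $\tau$. So Lemma \ref{lem:conv} applies, and $\zeta_\pm(\tau)$ converges in $L^2(\Hy)$ to a limit $\zeta_{\pm,\infty}$. As $e^{i\Theta^\eps}\phi^\eps=\eps s^{-3/2}u$, part (2) holds with
\begin{equation}\label{state}
z^\eps_{\pm,\infty}=\eps\gamma^2\zeta_{\pm,\infty}.
\end{equation}

\section{Schr\"odinger--Poisson profile and uniform-in-time non-relativistic limit}\label{sec:limit}

\subsection{Weak control of the profiles at large times}

\begin{lem}\label{lem:weak}
Let $b\in C_c^\infty(\R^3)$. There are $C_b$ and $\eps_b>0$ such that, for $\eps\le\eps_b$ and $1\le T\le t<\infty$,
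\[
|\la z^\eps_\pm(t)-z^\eps_\pm(T),b\ra|+|\la z^\eps_{\pm,\infty}-z^\eps_\pm(T),b\ra|\le C_b\big(T^{-1/3}+\eps^2\big).
\]
\end{lem}
\begin{proof}
Constants in this proof may depend on $b$. We regard $b(y)$ as a function on $\Hy$ with support $\cK$. On $\cK$ we have $\gamma=1+O(\eps^2)$, and so $\|db\|_{L^2(\Hy)}+\|b\|_{L^2(\Hy)}\lesssim\eps^{1/2}$.

We first bound the connection on $\cK$. In the coordinates $(t,y)$ it equals $\mathsf a\cdot dy$, where
\[
\mathsf a(0,y)=\eps\mathbf a_0(y),\qquad\partial_t\mathsf a=-(1+t)(E+\eps y\times B),
\]
with $E,B$ as in \eqref{MKG}. By \eqref{energy}, these fields are $O(\eps^{-1})$ in $L^2(\R^3)$. Over $\cK$, the hyperboloid $\Sigma_1$ lies in $\{0\le t\le C\eps^2\}$. So $\|\mathsf a\|_{L^2(\cK,dy)}\lesssim1$ on $\Sigma_1$. For the one-form $A(\tau)$ on $\Hy$ this means that $\|A(\tau_0)\|_{L^2(\cK)}\lesssim\eps^{1/2}$. By \eqref{global} it follows that
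\begin{equation}\label{Db}
\|Db\|_{L^2(\Hy)}\lesssim\eps^{1/2}(1+\tau-\tau_0)=\eps^{1/2}(1+\log s).
\end{equation}

Let $\eta=\rho^{-3/2}e^{\pm i(\rho-\rho_0)}b$, and let $n=\partial_\rho$ be the unit normal to the hyperboloids. Consider the vector field
\[
\mathcal X^\mu=\bar\eta\,\sD^\mu\Phi+(\partial_\rho\bar\eta)\,\Phi\,n^\mu .
\]
We have $\sD^\mu\sD_\mu\Phi=\Phi$, $\partial_\mu n^\mu=3/\rho$ and $(\partial_\rho^2+3\rho^{-1}\partial_\rho+1)\eta=-\frac34\rho^{-2}\eta$. Therefore
\[
\partial_\mu\mathcal X^\mu=\rho^{-2}\big(\overline{D\eta}\cdot D\Phi-\tfrac34\bar\eta\Phi\big),
\]
where the product is taken in the metric of $\Hy$. On the part of the support of $\eta$ where $t\ge T$, we have $s\ge(1+T)/2\ge1$. Hence \eqref{global} and \eqref{Db} give
\begin{equation}\label{divX}
\iint_{t\ge T}|\partial_\mu\mathcal X^\mu|\lesssim\int_{\rho\ge(1+T)/(2\eps^2)}\rho^{-3/2}\,\eps\,(1+\log s)\,d\rho\lesssim\eps^2T^{-1/3}.
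\end{equation}

Next we compute the fluxes. Since $n^0=\gamma$,
\[
\mathcal X^0=\mp i\bar\eta\,(\Phi\mp i\sD_0\Phi)+O\big(\eps^2|\eta||\Phi|\big).
\]
By \eqref{profiles} and \eqref{energy}, the flux through a slice of constant $t$ is therefore
\[
\mp2i\eps^2\big(\la z^\eps_\pm(t),b\ra_{L^2(\R^3)}+O(\eps^2)\big).
\]
The flux through a hyperboloid is exactly $\mp2i\la\zeta_\pm,b\ra_{L^2(\Hy)}$. By \eqref{state} and \eqref{zetamass}, as $\rho\to\infty$ it tends to
\[
\mp2i\eps^2\la z^\eps_{\pm,\infty},\gamma^2b\ra_{L^2(\R^3)}=\mp2i\eps^2\big(\la z^\eps_{\pm,\infty},b\ra_{L^2(\R^3)}+O(\eps^2)\big).
\]
The lemma follows from \eqref{divX} and the divergence theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

Write $z=(z_+,z_-)$, and similarly $z^\eps$, $z_\infty$ and $z^\eps_\infty$, with norms in $L^2(\R^3;\mathbb C^2)$. By \eqref{profiles}, the claim \eqref{main} says that $\sup_{t\ge0}\|z^\eps(t)-z(t)\|\to0$.

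Fix $T\ge1$. By Lemma \ref{lem:local} and the Sobolev inequality, $\Theta^\eps\to\Theta$ in $L^6_{\mathrm{loc}}(\R^3)$, uniformly for $t\in[0,T]$. Also, $\Psi^\eps-t/\eps^2\to0$ locally uniformly. The set $\{v_\pm(t):0\le t\le T\}$ is compact in $L^2$. So Lemma \ref{lem:local} gives
\begin{equation}\label{finite}
\lim_{\eps\to0}\sup_{0\le t\le T}\|z^\eps(t)-z(t)\|=0 .
\end{equation}

For later times, take $b\in C_c^\infty(\R^3;\mathbb C^2)$. The conservation of \eqref{energy} gives
\[
\|z^\eps(t)\|^2\le\mathfrak m+C\eps^2=\|z(T)\|^2+C\eps^2 .
\]
Hence, by Lemma \ref{lem:weak}, for all $t\ge T$,
\[
\|z^\eps(t)-b\|^2\le\|z(T)\|^2-2\re\la z^\eps(T),b\ra+\|b\|^2+C_b\big(T^{-1/3}+\eps^2\big).
\]
Together with \eqref{finite}, this yields
\[
\limsup_{\eps\to0}\ \sup_{t\ge0}\|z^\eps(t)-z(t)\|\le\big(\|z(T)-b\|^2+C_bT^{-1/3}\big)^{1/2}+\sup_{t\ge T}\|z(t)-b\| .
\]
The left side is independent of $T$ and $b$. As $T\to\infty$, the right side tends to $2\|z_\infty-b\|$ by Lemma \ref{lem:SP}. Letting $b\to z_\infty$, we obtain \eqref{main}.

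For $t\ge0$, \eqref{densities} follows from \eqref{main} and the Cauchy--Schwarz inequality. For $t\le0$ we use the time reversal
\[
(\phi,A_0,A)(t)\mapsto(\bar\phi,A_0,-A)(-t),\qquad v_\pm(t)\mapsto\overline{v_\pm}(-t),
\]
which preserves the equations and the class of data. \qed

\subsection{Proof of Theorem \ref{thm:scatter} (3)}

In Lemma \ref{lem:weak}, let first $\eps\to0$ and then $T\to\infty$. By \eqref{finite} and Lemma \ref{lem:SP}, we find that $z^\eps_\infty\to z_\infty$ in the sense of distributions. On the other hand, \eqref{state}, \eqref{zetamass} and Lemma \ref{lem:initial} give
\[
\|z^\eps_\infty\|^2=\eps^{-1}\sum_\pm\|\zeta_{\pm,\infty}\|_{L^2(\Hy)}^2\le\mathfrak m+C\eps=\|z_\infty\|^2+C\eps .
\]
So the convergence is strong in $L^2$. \qed

\end{document}
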